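\documentclass[a4paper,leqno,10pt]{article}
\usepackage[margin=26mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\relint}{relint}

\title{Lipschitz images of sets of positive measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

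\begin{abstract}
We prove that every set of positive Lebesgue measure in $\R^d$ can be
mapped onto a ball by a Lipschitz map. This answers a question of
Laczkovich in all dimensions. The map can be taken $1$-Lipschitz, with
the radius of the ball equal to one seventh of the volume radius of the
set, independently of $d$. We also prove that every compact set has a
$1$-Lipschitz image which is a polyhedron of almost the same volume.
This settles the compact case of a question of Kolmogorov. Both results
come from a lower bound for the Laplacian of an optimal transport
potential, which serves as a barrier on the complement of the set.
\end{abstract}

\section{Introduction}

We prove that a set of positive measure in $\R^d$, $d\ge1$, can be
contracted onto a ball of comparable size. A \emph{contraction} is a
$1$-Lipschitz map for the Euclidean norm, and
$\varrho(E)=(\cL^d(E)/\omega_d)^{1/d}$ is the volume radius of $E$.
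Our main result, Theorem~\ref{thm:ball}, provides for each measurable
$E\subset\R^d$ with $0<\cL^d(E)<\infty$ a contraction $f:\R^d\to\R^d$
such that
\[
 f(E)=\overline B_{\varrho(E)/7}(0).
\]
Since contractions do not increase volume, the radius is optimal up to
the factor $7$. For compact $A\subset\R^d$ and $\varepsilon>0$,
Theorem~\ref{thm:polyhedron} provides a contraction $f$ such that
\[
 f(A)\text{ is a polyhedron},\qquad
 \cL^d(f(A))\ge\cL^d(A)-\varepsilon .
\]
Both statements rest on Theorem~\ref{thm:closing}: for every open set $G$
of finite measure there is a contraction $P$ with
\[
 P(\R^d\setminus G)=\R^d,\qquad \sup_{x\in\R^d}|P(x)-x|\le\varrho(G).
\]
This bound on the displacement is sharp in every dimension.

Laczkovich~\cite{Laczkovich} asked whether every set of positive measure
in $\R^d$ has a ball among its Lipschitz images. For $d=1$ one integrates
the characteristic function of the set. The case $d=2$ is due to Preiss.
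Proofs based on the Erd\H os--Szekeres lemma were given by
Matou\v sek~\cite{Matousek} and by
Alberti--Cs\"ornyei--Preiss~\cite{ACP2005}, and Jones observed that the
planar case also follows from a theorem of Uy~\cite{Uy} on analytic
functions. Keleti--M\'ath\'e--Zindulka~\cite{KMZ} showed that compact
metric spaces of Hausdorff dimension greater than $d$ can be mapped onto
a $d$-cube, which leaves out the critical dimension. The question for
$d\ge3$ is recorded as open in \cite{ACP2010,KMZ,BalkaKeleti}, and we
know of no earlier solution.

Kolmogorov asked whether every planar set of finite measure can be
contracted onto a polygon with arbitrarily small loss of area.
Balka--Elekes--M\'ath\'e~\cite{BEM} gave a bounded open counterexample,
which has analogues in higher dimensions, and left the compact case open.
As far as we know, Theorem~\ref{thm:polyhedron} is new also for $d=2$.

The mechanism is taken from Santilli's proof of the isoperimetric
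inequality for varifolds \cite[Sections 5 and 6]{Santilli}, which builds
on Brendle--Eichmair~\cite{BrendleEichmair}. There, the transport between
a set and a ball produces a convex Lipschitz function on the whole space.
The arithmetic--geometric mean inequality bounds the absolutely
continuous part of its Laplacian from below, and convexity controls the
singular part. We need only the flat case, whose ingredients go back to
Brenier~\cite{Brenier} and McCann~\cite{McCann}. In \cite{Santilli} the
resulting inequality is integrated over the set. We apply it to the
\emph{complement} of the set and use it in a maximum principle: no
paraboloid of unit opening can touch the potential from above there.
The map which sends a touching point to the vertex of its paraboloid is
then the required contraction. Sliding paraboloids are standard in the
Alexandrov--Bakelman--Pucci method \cite{Cabre,Savin}, and the
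sup-convolution and the proximal map which encode them are those of
Lasry--Lions~\cite{LasryLions} and Moreau~\cite{Moreau}.

\subsection*{Notation}

Open and closed balls are denoted by $B_r(a)$ and $\overline B_r(a)$,
Lebesgue outer measure by $\cL^d$, and $\omega_d=\cL^d(B_1(0))$.
We shall use that a contraction $f:\R^d\to\R^d$ satisfies
$\cL^d(f(S))\le\cL^d(S)$ for every $S$, and that the nearest-point
projection onto a closed convex set is a contraction.
A \emph{polyhedron} is a finite union of closed simplices of arbitrary
dimensions, and its dimension is the largest of these. The affine hull
and the relative interior of a simplex $\sigma$ are $\aff\sigma$ and
$\relint\sigma$.

\section{Background on convex potentials}
\subsection{The transport potential}

A convex function $u:\R^d\to\R$ has a second-order Taylor expansion at
almost every point. We write $\nabla^2u$ for the nonnegative symmetric
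matrix in this expansion, and $\Delta u$ for the distributional Laplacian.

\begin{theorem}[Laplacian of a convex function]\label{thm:alexandrov}
If $u:\R^d\to\R$ is convex, then
\[
 \Delta u=(\trace\nabla^2u)\,\cL^d+\Delta^{\rm s}u,
\]
where $\Delta^{\rm s}u$ is a nonnegative Radon measure singular with
respect to $\cL^d$.
\end{theorem}
\begin{proof}
This is contained in \cite[Sections 6.3 and 6.4]{EvansGariepy}. Its
counterpart on varifolds is \cite[Theorem 5.1]{Santilli}.
\end{proof}

\begin{theorem}[Brenier, McCann]\label{thm:brenier}
Let $G\subset\R^d$ be bounded, open and nonempty, and let $r>0$. There is
a convex function $u:\R^d\to\R$ with $\Lip u\le r$ such that
\begin{equation}\label{eq:MA}
 \det\nabla^2u=\bigl(r/\varrho(G)\bigr)^d
 \qquad\text{almost everywhere in }G.
\end{equation}
\end{theorem}
\begin{proof}
By \cite{Brenier}, the gradient of a convex function $u$ pushes the
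uniform probability on $G$ forward to the uniform probability on
$B_r(0)$. The function can be chosen as a supremum of affine functions
with slopes in $\overline B_r(0)$, and so it is finite and $r$-Lipschitz
on $\R^d$; see also \cite[Theorem 2.3]{Santilli}.
Identity \eqref{eq:MA} is the Jacobian equation of
\cite[Theorem 4.4]{McCann}.
\end{proof}

\subsection{The proximal map}

\begin{lemma}[cf.\ \cite{Moreau}]\label{lem:prox}
Let $v:\R^d\to\R$ be convex with $\Lip v\le r$. For each $x\in\R^d$ there
is exactly one point $y=P_v(x)$ with $x-y\in\partial v(y)$. Moreover:
\begin{enumerate}
\item $P_v$ is a contraction and $|P_v(x)-x|\le r$ for every $x$;
\item $P_v$ maps closed sets to closed sets;
\item each fiber $P_v^{-1}(y)=y+\partial v(y)$ is nonempty and convex,
and it is a single point if $v$ is differentiable at $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
The condition $x-y\in\partial v(y)$ characterizes the minimum point of
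the strictly convex coercive function $v+\frac12|\cdot-x|^2$.
Subgradients of $v$ have length at most $r$. If $y=P_v(x)$ and
$y'=P_v(x')$, the monotonicity of $\partial v$ gives
$|y-y'|^2\le(x-x')\cdot(y-y')$. This proves 1. A continuous map with
bounded displacement is proper, which gives 2, and 3 follows from the
definition.
\end{proof}

\section{The Laplacian of the potential as a barrier}

For a convex Lipschitz function $u:\R^d\to\R$ define
\begin{equation}\label{eq:supconv}
 \widehat u(y)=\max_{z\in\R^d}\bigl\{u(z)-\tfrac12|z-y|^2\bigr\}.
\end{equation}
The maximum exists because $u$ grows at most linearly. The
\emph{contact set} $\cC(u)$ consists of the points $x$ at which the
maximum in \eqref{eq:supconv} is attained for at least one $y\in\R^d$.

\begin{lemma}[No contact in $G$]\label{lem:barrier}
Let $G$ be bounded, open and nonempty, let $r>\varrho(G)$, and let $u$ be
given by Theorem~\ref{thm:brenier}. Then $\cC(u)\cap G=\varnothing$.
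\end{lemma}
\begin{proof}
Put $a=r/\varrho(G)>1$. By \eqref{eq:MA} and the arithmetic--geometric
mean inequality, $\trace\nabla^2u\ge da$ almost everywhere in $G$. As the
singular part in Theorem~\ref{thm:alexandrov} is nonnegative,
\begin{equation}\label{eq:laplacian}
 \Delta u\ge da\qquad\text{in $G$, in the sense of distributions.}
\end{equation}
Suppose that $x\in G$ attains the maximum in \eqref{eq:supconv} for some
$y$. The continuous function
\[
 w(z)=u(z)-\tfrac12|z-y|^2-\tfrac{a-1}2|z-x|^2
\]
then satisfies $w(z)<w(x)$ for all $z\ne x$. On the other hand,
$\Delta w\ge0$ in $G$ by \eqref{eq:laplacian}. Hence $w(x)$ is at most
the mean of $w$ over small balls centered at $x$, a contradiction.
\end{proof}

\begin{lemma}[Contact in every fiber]\label{lem:fibers}
Let $u:\R^d\to\R$ be convex with $\Lip u\le r$. Then $\widehat u$ is
convex and $\Lip\widehat u\le r$. If $x$ attains the maximum in
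\eqref{eq:supconv} for $y$, then $P_{\widehat u}(x)=y$ and $|x-y|\le r$.
In particular, every fiber of $P_{\widehat u}$ meets $\cC(u)$.
\end{lemma}
\begin{proof}
The formula $\widehat u(y)=\max_\xi\{u(y+\xi)-\frac12|\xi|^2\}$ exhibits
$\widehat u$ as a maximum of convex $r$-Lipschitz functions. Let $x$ be a
maximum point for $y$. For $e\in\R^d$ and $0<t\le1$, convexity and
\eqref{eq:supconv} give
\[
 \widehat u(y+e)-\widehat u(y)
 \ge\frac{\widehat u(y+te)-\widehat u(y)}t
 \ge\frac{|x-y|^2-|x-y-te|^2}{2t}
 =(x-y)\cdot e-\frac t2|e|^2 .
\]
Letting $t\downarrow0$, we find $x-y\in\partial\widehat u(y)$. The
assertions now follow from Lemma~\ref{lem:prox}.
\end{proof}

\begin{theorem}[Closing an open set]\label{thm:closing}
Let $G\subset\R^d$ be open with $\cL^d(G)<\infty$. There is a convex
function $v:\R^d\to\R$ with $\Lip v\le\varrho(G)$ such that the
contraction $P=P_v$ satisfies
\[
 P(\R^d\setminus G)=\R^d,\qquad
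 |P(x)-x|\le\varrho(G)\quad(x\in\R^d).
\]
\end{theorem}
\begin{proof}
If $G$ is empty, take $v=0$. Otherwise put $G_j=G\cap B_j(0)$ and
$r_j=\varrho(G)+1/j$, with $j$ so large that $G_j\ne\varnothing$. Let
$u_j$ be the potential of Theorem~\ref{thm:brenier} for $G_j$ and $r_j$,
and put $v_j=\widehat u_j-\widehat u_j(0)$. Along a subsequence, $v_j$
converges locally uniformly to a convex function $v$ with
$\Lip v\le\varrho(G)$.

Fix $y\in\R^d$. Lemmas \ref{lem:barrier} and \ref{lem:fibers} provide
points $x_j\notin G_j$ with $x_j-y\in\partial v_j(y)$ and
$|x_j-y|\le r_j$. They form a bounded sequence, so $x_j\notin G$ for
large $j$. A cluster point $x$ lies in the closed set $\R^d\setminus G$.
Passing to the limit in the subgradient inequality gives
$x-y\in\partial v(y)$, that is, $P_v(x)=y$. The bound on the displacement
is part of Lemma~\ref{lem:prox}.
\end{proof}

\begin{remark}
The bound cannot be lowered: if $G=B_r(0)$, any map which sends a point
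of $\R^d\setminus G$ to the origin moves that point by at least
$r=\varrho(G)$.
\end{remark}

\begin{corollary}[Subsets of a ball]\label{cor:dense}
Let $E\subset\R^d$ be compact, let $t>0$, and suppose that
$r:=\varrho(B_t(0)\setminus E)<t$. Then there is a contraction
$P:\R^d\to\R^d$ with $P(E)\supset\overline B_{t-r}(0)$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:closing} to $G=B_t(0)\setminus E$. Each
$y\in B_{t-r}(0)$ equals $P(x)$ for some $x\notin G$ with $|x-y|\le r$.
Then $x\in B_t(0)\setminus G\subset E$. Since $P(E)$ is compact, it
contains the closed ball as well.
\end{proof}

\section{Mapping onto a ball}

Corollary~\ref{cor:dense}, applied to a compact subset of $E$ in a ball
around one of its density points, already answers the question of
Laczkovich. That ball may be very small. To obtain a radius which depends
only on the measure, we first superimpose well-separated pieces of $E$
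until they almost fill a large ball.

\begin{lemma}[Superposition]\label{lem:stack}
Let $E\subset\R^d$ be compact with $\cL^d(E)>0$, and let $t>0$. There is
a contraction $h:\R^d\to\R^d$ such that
\begin{equation}\label{eq:stack}
 \cL^d\bigl(B_t(0)\setminus h(E)\bigr)
 \le\omega_dt^d\exp\Bigl(-\frac{\cL^d(E)}{\omega_d(3t)^d}\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
Write $b=\omega_d(3t)^d$, $E_0=E$ and $U_0=B_t(0)$.

\medskip\noindent\emph{Step 1: the choice of the pieces.}
Suppose that a compact set $E_{i-1}\subset E$ and a measurable set
$U_{i-1}\subset B_t(0)$ have been constructed. If one of them is null, we
stop. Otherwise, for $a\in\R^d$, put
\[
 \varphi(a)=\cL^d\bigl(U_{i-1}\cap(E_{i-1}-a)\bigr),\qquad
 \psi(a)=\cL^d\bigl(E_{i-1}\cap B_{3t}(a)\bigr).
\]
Then $0\le\varphi\le\psi$, and Fubini's theorem gives
\[
 \int\varphi\dd a=\cL^d(U_{i-1})\,\cL^d(E_{i-1}),\qquad
 \int\psi\dd a=b\,\cL^d(E_{i-1})>0 .
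\]
Hence there is a point $a_i$ with
\[
 m_i:=\psi(a_i)>0,\qquad \varphi(a_i)\ge\cL^d(U_{i-1})\,m_i/b>0 .
\]
Define
\[
 A_i=E_{i-1}\cap\overline B_t(a_i),\qquad
 E_i=E_{i-1}\setminus B_{3t}(a_i),\qquad
 U_i=U_{i-1}\setminus(A_i-a_i).
\]
Since $U_{i-1}\subset B_t(0)$, the part removed from $U_{i-1}$ has
measure $\varphi(a_i)$. Thus $A_i\ne\varnothing$ and
\begin{equation}\label{eq:decay}
 \cL^d(U_i)\le(1-m_i/b)\,\cL^d(U_{i-1})\le e^{-m_i/b}\,\cL^d(U_{i-1}),
 \qquad \cL^d(E_i)=\cL^d(E_{i-1})-m_i .
\end{equation}

\medskip\noindent\emph{Step 2: termination.}
For $j<i$ the set $A_i$ is disjoint from $B_{3t}(a_j)$, while
$A_j\subset\overline B_t(a_j)$. Therefore
\begin{equation}\label{eq:separated}
 \dist(A_i,A_j)\ge2t .
\end{equation}
As $E$ is bounded, the construction stops after a finite number $n$ of
steps. Either $U_n$ is null, or $E_n$ is null and
$m_1+\dots+m_n=\cL^d(E)$. In both cases \eqref{eq:decay} shows that
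$\cL^d(U_n)$ is at most the right side of \eqref{eq:stack}.

\medskip\noindent\emph{Step 3: the map.}
Set $h(x)=x-a_i$ for $x\in A_i$. This map is an isometry on each $A_i$,
and its values lie in $\overline B_t(0)$, a set of diameter $2t$. By
\eqref{eq:separated} it is a contraction on $A_1\cup\dots\cup A_n$.
Kirszbraun's theorem \cite[2.10.43]{Federer} extends it to a contraction
of $\R^d$. Finally, $B_t(0)\setminus h(E)\subset U_n$.
\end{proof}

\begin{theorem}[Contraction onto a ball]\label{thm:ball}
Let $d\ge1$ and let $E\subset\R^d$ be measurable with
$0<\cL^d(E)<\infty$. There is a contraction $f:\R^d\to\R^d$ such that
\[
 f(E)=\overline B_{\varrho(E)/7}(0).
\]
\end{theorem}
\begin{proof}
Since $e^2>7$, we have $(1-e^{-2})/6>1/7$. By inner regularity there is a
compact set $E'\subset E$ for which $t=\varrho(E')/6$ satisfies
$(1-e^{-2})t\ge\varrho(E)/7$. Let $h$ be the map of
Lemma~\ref{lem:stack} for $E'$ and $t$. The exponent in \eqref{eq:stack}
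equals $-2^d$, and $2^d\ge2d$. Thus
\[
 \varrho\bigl(B_t(0)\setminus h(E')\bigr)\le t\exp(-2^d/d)\le te^{-2}.
\]
Corollary~\ref{cor:dense}, applied to the compact set $h(E')$, gives a
contraction $P$ with
\[
 P(h(E))\supset P(h(E'))\supset\overline B_{(1-e^{-2})t}(0)
 \supset\overline B_{\varrho(E)/7}(0).
\]
Let $f$ be $P\circ h$ followed by the nearest-point projection onto the
last ball.
\end{proof}

\begin{corollary}[Spaces which map onto a ball]
A compact metric space admits a Lipschitz surjection onto a
$d$-dimensional ball if and only if one of its Lipschitz images in $\R^d$
has positive measure.
\end{corollary}
\begin{proof}
Necessity is clear. For sufficiency, compose with the map of
Theorem~\ref{thm:ball}.
\end{proof}

\begin{remark}
The map in Theorem~\ref{thm:ball} cannot in general be of class $C^1$.
Let $E$ be compact and nowhere dense, and let $f\in C^1(\R^d;\R^d)$. The
critical points in $E$ have a compact null image. The rest of $E$ is a
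countable union of compact sets, each contained in an open set on which
$f$ is a diffeomorphism. By Baire's theorem, $f(E)$ has empty interior.
\end{remark}

\section{Mapping onto a polyhedron}

For $0\le k\le d$, let $\cP_k(\R^d)$ be the class of sets $Y\cup Z$,
where $Y$ is a polyhedron and $Z$ is a compact subset of a polyhedron of
dimension at most $k$. Every compact set belongs to $\cP_d(\R^d)$, and
the members of $\cP_0(\R^d)$ are polyhedra. We shall lower $k$ one unit
at a time.

The following facts are standard; see \cite[Chapter 2]{RourkeSanderson}.
The intersection of two polyhedra is a polyhedron. A piecewise affine map
sends a polyhedron to a polyhedron of no larger dimension. Given finitely
many polyhedra in a closed cube, the cube has a triangulation in which
each of them is a union of simplices. The union of the simplices of
dimension at most $j$ in a triangulation $\cT$ is denoted by $\cT^j$.

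\subsection{The top dimension}

\begin{lemma}[Piecewise affine potentials]\label{lem:null}
Let $N\subset\R^d$ be compact with $\cL^d(N)=0$, and let $r>0$. There is
a maximum $v$ of finitely many affine functions such that $\Lip v\le r$
and $v$ is not differentiable at any point of $P_v(N)$.
\end{lemma}
\begin{proof}
Choose a nonempty bounded open set $G\supset N$ with $\varrho(G)<r$, and
let $u$ be given by Theorem~\ref{thm:brenier}. Take a supporting affine
function of $u$ at each point of a dense sequence, and let $u_j$ be the
maximum of the first $j$ of them. Then $\Lip u_j\le r$ and $u_j\to u$
locally uniformly.

We claim that $\cC(u_j)\cap N=\varnothing$ for large $j$. If not, there
are, for infinitely many $j$, points $x_j\in N$ and $y_j\in\R^d$ with
\[
 u_j(z)-\tfrac12|z-y_j|^2\le u_j(x_j)-\tfrac12|x_j-y_j|^2
 \qquad(z\in\R^d).
\]
Lemma~\ref{lem:fibers} gives $|x_j-y_j|\le r$. Along a subsequence,
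$x_j\to x\in N$ and $y_j\to y$. The inequality passes to the limit for
each $z$, so $x\in\cC(u)\cap G$. This contradicts
Lemma~\ref{lem:barrier}.

Fix such a large $j$, write $u_j(z)=\max_i(\xi_i\cdot z+b_i)$, and put
$v=\widehat u_j$. Exchanging the two maxima, we obtain
\[
 v(y)=\max_i\bigl(\xi_i\cdot y+b_i+\tfrac12|\xi_i|^2\bigr).
\]
If $v$ is differentiable at $y$, then $P_v^{-1}(y)$ is a single point.
By Lemma~\ref{lem:fibers} this point belongs to $\cC(u_j)$, and hence not
to $N$.
\end{proof}

\begin{lemma}[Reduction in the top dimension]\label{lem:top}
Let $A\subset\R^d$ be compact and $\varepsilon>0$. There is a contraction
$g:\R^d\to\R^d$ such that
\[
 \sup_{x\in\R^d}|g(x)-x|\le\varepsilon,\qquad
 g(A)\in\cP_{d-1}(\R^d),\qquad
 \cL^d(g(A))\ge\cL^d(A)-\varepsilon .
\]
\end{lemma}
\begin{proof}
We may assume $A\ne\varnothing$. Choose a bounded open set $O\supset A$
with $\cL^d(O\setminus A)\le\varepsilon$, and fix $r>0$ with
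$2r<\min\{\varepsilon,\dist(A,\R^d\setminus O)\}$.

\medskip\noindent\emph{Step 1: an image with null boundary.}
Let $U\supset A$ be a finite union of open cubes with
$\varrho(U\setminus A)\le r$, and let $P$ be the map of
Theorem~\ref{thm:closing} for $G=U\setminus A$. The sets $A'=P(A)$ and
$N=P(\partial U)$ are compact, and $N$ is null. We show that
\begin{equation}\label{eq:boundary}
 \partial A'\subset N .
\end{equation}
Let $y\in A'\setminus N$. The fiber $P^{-1}(y)$ is convex, meets $U$ and
avoids $\partial U$, so it is contained in $U$. Thus $y$ belongs to
$W=\R^d\setminus P(\R^d\setminus U)$, which is open by
Lemma~\ref{lem:prox}. The fiber over any point of $W$ lies in $U$ and
contains a point outside $G$. Such a point is in $A$. Hence
$W\subset A'$, and $y$ is an interior point of $A'$. This proves
\eqref{eq:boundary}.

\medskip\noindent\emph{Step 2: flattening the boundary.}
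Let $v$ be given by Lemma~\ref{lem:null} for $N$ and $r$, and put
$Q=P_v$. Write $v=\max_i\ell_i$ with finitely many distinct affine
functions $\ell_i$, of gradients $\xi_i$. The sets
\[
 D_i=\{y:\ell_i(y)>\ell_j(y)\text{ for all }j\ne i\}
\]
are open and convex, and $S=\R^d\setminus\bigcup_iD_i$ is a closed subset
of a finite union of hyperplanes. For $y\in D_i$ the function $v$ is
differentiable at $y$ and $Q^{-1}(y)=\{y+\xi_i\}$. So the connected set
$D_i+\xi_i$ does not meet $N$. By \eqref{eq:boundary} it is either
contained in $A'$ or disjoint from $A'$. Accordingly, $D_i$ is either
contained in the compact set $Q(A')$ or disjoint from it. In the first
case $\overline D_i$ is a polyhedron contained in $Q(A')$. Thus $Q(A')$
is the union of a polyhedron and the compact set $Q(A')\cap S$, and so
belongs to $\cP_{d-1}(\R^d)$.

\medskip\noindent\emph{Step 3: the volume.}
The contraction $g=Q\circ P$ is onto and moves points by at most $2r$.
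Every point of $A$ therefore has a preimage in $O$, and
\[
 \cL^d(A)\le\cL^d(g(O))\le\cL^d(g(A))+\cL^d(O\setminus A)
 \le\cL^d(g(A))+\varepsilon .\qedhere
\]
\end{proof}

\subsection{Faces of lower dimension}

In this subsection $K\subset\R^d$ is a closed cube. For a simplex
$\sigma$, let $\pi_\sigma$ be the orthogonal projection onto
$\aff\sigma$. A continuous map \emph{respects} a triangulation $\cT$ of
$K$ if it sends each simplex of $\cT$ into itself. It then sends each
simplex \emph{onto} itself. Indeed, on the boundary of a simplex it is
homotopic to the identity through the affine homotopy, and degree theory
applies.

\begin{lemma}[Collapsing a neighborhood of a skeleton]\label{lem:collar}
Let $\cT$ be a triangulation of $K$, $0\le j\le d-1$ and $\varepsilon>0$.
There is a piecewise affine map $\Phi:K\to K$ which respects $\cT$,
satisfies $\Lip\Phi\le1+\varepsilon$ and
$|\Phi(x)-x|\le\varepsilon$ on $K$, and sends a relative neighborhood of
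$\cT^j$ in $K$ into $\cT^j$.
\end{lemma}
\begin{proof}
\emph{Step 1: a smooth map.}
We construct, by induction on $j$, smooth maps $\Psi:\R^d\to\R^d$ which
respect $\cT$, have Lipschitz constant at most $1+\varepsilon'$ and
displacement at most $\varepsilon'$ for any prescribed $\varepsilon'>0$,
and satisfy:
\begin{itemize}
\item[$(*_j)$] each point of $\cT^j$ has a neighborhood in $\R^d$ which
$\Psi$ sends into a single simplex of $\cT$ of dimension at most $j$.
\end{itemize}
The induction starts with the identity for $j=-1$. Let $\Psi'$ satisfy
$(*_{j-1})$, and let $W\supset\cT^{j-1}$ be the open set of all points
having a neighborhood as in $(*_{j-1})$.

For a $j$-simplex $\sigma$, the set $\sigma\setminus W$ is a compact
subset of $\relint\sigma$. Choose a smooth function
$\chi:\aff\sigma\to[0,1]$ with compact support in $\relint\sigma$ which
equals $1$ near $\sigma\setminus W$. Given $\delta,\eta>0$, choose a
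smooth $\kappa:[0,\infty)\to[0,1]$ which equals $1$ near $0$, vanishes on
$[\eta,\infty)$, and satisfies $|s\kappa'(s)|\le\delta$. A slowly varying
function of $\log s$ will do. With $q=x-\pi_\sigma x$, set
\[
 \Theta_\sigma(x)=x-\chi(\pi_\sigma x)\,\kappa(|q|)\,q .
\]
This map moves points by at most $\eta$. Its differential is the sum of a
linear map of norm at most $1$ and a term of norm at most
$\eta\Lip\chi+\delta$. It is the identity outside the compact set
$\{x:\pi_\sigma x\in\spt\chi,\ |q|\le\eta\}$. For small $\eta$ this set
meets only simplices which contain $\sigma$. If $x$ lies in the set and
in such a simplex, then $\Theta_\sigma(x)$ lies on the segment from $x$
to $\pi_\sigma x\in\sigma$. Hence $\Theta_\sigma$ respects $\cT$. It
fixes $\sigma$ pointwise, is the identity near every other simplex of
dimension at most $j$, and equals $\pi_\sigma$ near
$\sigma\setminus W$.

Let $\Theta$ be the composition of all the $\Theta_\sigma$, and put
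$\Psi=\Psi'\circ\Theta$. At a point of $\cT^j\cap W$, property $(*_j)$
follows from $(*_{j-1})$, since $\Theta$ is continuous and fixes the
point. A point of $\sigma\setminus W$ has a neighborhood which $\Theta$
sends into $\sigma$, and $\Psi'(\sigma)\subset\sigma$. The required
bounds hold if the bounds for $\Psi'$, then $\delta$, and then $\eta$ are
chosen small.

\medskip\noindent\emph{Step 2: interpolation.}
Take $\Psi$ with $\varepsilon'=\varepsilon/2$. There are subdivisions
$\cT_m$ of $\cT$ with mesh tending to zero and with uniformly
nondegenerate simplices \cite[Appendix II]{Whitney}. Let $\Phi_m$ be
affine on each simplex of $\cT_m$ and equal to $\Psi$ at the vertices. By
convexity of the simplices, $\Phi_m$ respects $\cT$. By nondegeneracy,
$\Phi_m\to\Psi$ in $W^{1,\infty}$ on $K$. As $K$ is convex, the two
bounds in the statement hold for large $m$.

For large $m$, each simplex of $\cT_m$ which meets $\cT^j$ is contained
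in one of the neighborhoods in $(*_j)$, by the Lebesgue number lemma. Its
vertices, and hence all its points, are sent by $\Phi_m$ into one simplex
of $\cT^j$. The union of these simplices of $\cT_m$ is a relative
neighborhood of $\cT^j$ in $K$. Take $\Phi=\Phi_m$.
\end{proof}

\begin{lemma}[Reduction in dimension $k$]\label{lem:lower}
Let $1\le k\le d-1$, $X\in\cP_k(\R^d)$ and $\varepsilon>0$. There is a
map $f:\R^d\to\R^d$ with $\Lip f\le1+\varepsilon$ such that
\[
 \sup_{x\in X}|f(x)-x|\le\varepsilon,\qquad
 f(X)\in\cP_{k-1}(\R^d),\qquad \cL^d(f(X))\ge\cL^d(X).
\]
\end{lemma}
\begin{proof}
Write $X=Y\cup Z$ as in the definition of $\cP_k(\R^d)$. Choose a cube
$K$ and a triangulation $\cT$ of $K$ such that $Y$ is a union of
simplices and $Z\subset\cT^k$. Let $\Phi$ be given by
Lemma~\ref{lem:collar} with $j=k-1$ and a small parameter
$\varepsilon'$. Let $W\supset\cT^{k-1}$ be relatively open in $K$ with
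$\Phi(W)\subset\cT^{k-1}$. Below, $\sigma$ ranges over the $k$-simplices
of $\cT$.

\medskip\noindent\emph{Step 1: a map on each face.}
Choose a $k$-simplex $\sigma'\subset\relint\sigma$ with
$\sigma\setminus\sigma'\subset W$. Choose
$\chi_\sigma\in C_c^\infty(\R^d;[0,1])$ equal to $1$ near $\sigma'$, in
such a way that the supports are pairwise disjoint and $\spt\chi_\sigma$
meets only simplices containing $\sigma$. These choices are made before
that of the parameter $r>0$.

Lemma~\ref{lem:top}, applied in $\aff\sigma\cong\R^k$, gives a
contraction $g_\sigma$ of $\aff\sigma$ which moves points by at most $r$
and satisfies $g_\sigma(Z\cap\sigma)\in\cP_{k-1}(\aff\sigma)$. Define
\[
 g(x)=x+\sum_\sigma\chi_\sigma(x)
 \bigl(g_\sigma(\pi_\sigma x)-\pi_\sigma x\bigr).
\]
The map $x\mapsto g_\sigma(\pi_\sigma x)+(x-\pi_\sigma x)$ is a
contraction of $\R^d$, and on $\spt\chi_\sigma$ the map $g$ interpolates
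between it and the identity with weight $\chi_\sigma$. The product rule
gives
\[
 |g(x)-x|\le r,\qquad \Lip g\le1+r\max_\sigma\Lip\chi_\sigma .
\]

For small $r$ the map $g$ respects $\cT$. To see this, let $\tau\in\cT$
and $x\in\tau\cap\spt\chi_\sigma$, so that $\tau\supset\sigma$. The
compact set $\spt\chi_\sigma$ avoids the faces of $\tau$ which do not
contain $\sigma$. Hence the barycentric coordinates of $x$ in $\tau$
which correspond to the vertices of $\sigma$ have a positive lower bound
independent of $x$. The vector $g(x)-x$ is parallel to $\sigma$, so it
changes only these coordinates, and by $O(r)$.

\medskip\noindent\emph{Step 2: the image.}
Take $r$ also so small that $\chi_\sigma=1$ at all points within distance
$r$ of $\sigma'$. Then
\begin{equation}\label{eq:face}
 g(Z)\cap\sigma'=g_\sigma(Z\cap\sigma)\cap\sigma' .
\end{equation}
Indeed, if $x\in Z$ and $g(x)\in\sigma'$, then $x\in\sigma$, because
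$Z\subset\cT^k$ and $g$ respects $\cT$. If $x\in\sigma$ and one of
$g(x)$, $g_\sigma(x)$ lies in $\sigma'$, then $\chi_\sigma(x)=1$, and the
two values agree.

By \eqref{eq:face}, $g(Z)\cap\sigma'$ is the union of a polyhedron
$Y_\sigma$ and a subset of a polyhedron $T_\sigma\subset\sigma'$ of
dimension at most $k-1$. The remainder of $g(Z)$ lies in
$\cT^k\setminus\bigcup_\sigma\sigma'\subset W$. Let $f$ be the
nearest-point projection onto $K$ followed by $\Phi\circ g$. Then $f$
respects $\cT$, so $f(Y)=Y$, and
\[
 f(X)=\Bigl(Y\cup\bigcup_\sigma\Phi(Y_\sigma)\Bigr)\cup\bigl(f(X)\cap T\bigr),
 \qquad T=\cT^{k-1}\cup\bigcup_\sigma\Phi(T_\sigma).
\]
Since $\Phi$ is piecewise affine, the first set in parentheses is a
polyhedron, and $T$ is a polyhedron of dimension at most $k-1$. Thus
$f(X)\in\cP_{k-1}(\R^d)$. As $Z$ is null,
$\cL^d(f(X))\ge\cL^d(Y)=\cL^d(X)$. The bounds on $\Lip f$ and on the
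displacement hold if $\varepsilon'$, and then $r$, are small enough.
\end{proof}

\subsection{The question of Kolmogorov}

\begin{theorem}[Contraction onto a polyhedron]\label{thm:polyhedron}
Let $d\ge1$, let $A\subset\R^d$ be compact, and let $\varepsilon>0$.
There is a contraction $f:\R^d\to\R^d$ such that $f(A)$ is a polyhedron
and
\[
 \cL^d(f(A))\ge\cL^d(A)-\varepsilon,\qquad
 \sup_{x\in A}|f(x)-x|\le\varepsilon .
\]
\end{theorem}
\begin{proof}
Let $0<\delta<1$. Apply Lemma~\ref{lem:top} to $A$, and then
Lemma~\ref{lem:lower} to the successive images for $k=d-1,\dots,1$, each
time with $\delta$ in place of $\varepsilon$. The composition $F$ of
these $d$ maps satisfies
\[
 \Lip F\le(1+\delta)^{d-1},\qquad
 \sup_{x\in A}|F(x)-x|\le d\delta,\qquad
 \cL^d(F(A))\ge\cL^d(A)-\delta,
\]
and $F(A)\in\cP_0(\R^d)$ is a polyhedron. The map
$f=(1+\delta)^{1-d}F$ is a contraction, and $f(A)$ is again a polyhedron.
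Since $A$ is bounded, the two remaining inequalities hold when $\delta$
is small.
\end{proof}

\begin{corollary}[Measurable sets]\label{cor:measurable}
Let $E\subset\R^d$ be measurable with $\cL^d(E)<\infty$, and let
$\varepsilon>0$. There is a contraction $f:\R^d\to\R^d$ such that $f(E)$
contains a polyhedron of measure at least $\cL^d(E)-\varepsilon$.
\end{corollary}
\begin{proof}
Choose a compact set $A\subset E$ with
$\cL^d(E\setminus A)\le\varepsilon/2$, and apply
Theorem~\ref{thm:polyhedron} with $\varepsilon/2$.
\end{proof}

\begin{remark}
By the counterexample of \cite{BEM}, compactness cannot be dropped from
Theorem~\ref{thm:polyhedron}, and the word ``contains'' in
Corollary~\ref{cor:measurable} cannot be replaced by ``is'', even for
bounded open subsets of the plane.
\end{remark}

\end{document}
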